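# On Rayleigh's criterion for three-dimensional disturbances of rotating ideal fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rayleigh's criterion decides whether a circular flow of an ideal fluid is stable to axisymmetric disturbances. We prove that for Couette flow between cylinders of any radii it also decides stability to all three-dimensional normal modes. We prove as well that a circular flow in an annulus has no growing mode if its velocity and vorticity are non-negative and non-increasing. Keplerian flow is an example. Monotone vorticity alone is not enough, as an explicit unstable columnar vortex shows. The method comes from the Weyl–Sims theory of equations with complex coefficients, with the half-plane of that theory replaced by a moving sector.

## 1 Introduction

In [12] Rayleigh studied an incompressible inviscid fluid moving in circles about an axis with angular velocity $\Omega(r)$. Write
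$$V=r\Omega,\qquad W=2\Omega+r\Omega',\qquad \Phi=2\Omega W$$
for the velocity, the vorticity and the Rayleigh discriminant. His criterion, proved by Synge [14], is that axisymmetric growing modes are absent exactly when $\Phi\ge0$. He had shown earlier [11] that plane growing modes are absent when $W$ is monotone. Neither result covers disturbances whose azimuthal and axial wavenumbers $n,k$ are both non-zero; see [3, Chapter VII] and [6, §15].

Howard and Gupta [9] excluded growth when $4k^2\Phi\ge n^2\Omega'^2$ everywhere, a condition which fails for long waves. The best result known to us for all wavenumbers is that of Gallay and Smets [7]. They proved that a columnar vortex in $\mathbf R^3$ is spectrally stable if, besides some conditions at $0$ and $\infty$, both $W$ and $\Phi/\Omega'^2$ are decreasing.

However, $\Phi/\Omega'^2$ *increases* for the two flows to which Rayleigh's criterion is most often applied. These are Couette flow $\Omega=A+B/r^2$ (with $AB\neq0$, $\Phi\ge0$) and Keplerian flow $\Omega=r^{-3/2}$, the basic model of an accretion disc [1]. To our knowledge it has remained open whether these flows can have growing three-dimensional modes, and also whether the hypothesis on $\Phi/\Omega'^2$ in [7] is needed. We answer these questions as follows.

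(I) Couette flow between any two coaxial cylinders has no growing mode if and only if $\Phi\ge0$ (Theorem 5.1).

(II) A flow between coaxial cylinders with $W\ge0$, $W'\le0$ and $V'\le0$ has no growing mode. This includes Keplerian flow (Theorem 5.2).

(III) For small $\delta>0$ the vortex $\Omega=(1+r^2)^{-1}+(1+\delta^2r^2)^{-1}$ has a growing mode, although $\Phi>0$ and $W'<0$ (Theorem 5.3). So Rayleigh's two conditions together do not imply stability.

Our starting point is the extension by Brown, McCormack, Evans and Plum [2] of the theory of Sims [13]. When the complex coefficients of a Sturm–Liouville equation lie in a suitably rotated half-plane, the Möbius maps defined by its solutions carry a half-plane onto nested discs. This confines the $m$-function, whose poles are the eigenvalues. In the present problem a fixed half-plane gives only the Howard–Gupta condition. In Section 2 we use instead the intersection of two half-planes, one of which turns and slides as $r$ varies. Section 3 studies the $m$-function near the real axis, Section 4 relates it to the spectrum, and Section 5 proves (I)–(III).

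All the results are linear and inviscid. With viscosity, Deguchi [5] found numerically that some Couette flows with $\Phi>0$ are unstable.

## 2 The nested-sector theory

Let $0<r_1<r_2<\infty$ and let $\Omega\in C^2[r_1,r_2]$ be real. Consider a disturbance with velocity $(u,v,w)$ and pressure $p$, proportional to $e^{i(n\theta+kx_3-\omega t)}$, where $n\in\mathbf Z$ and $k\in\mathbf R$. With $\gamma=n\Omega-\omega$, the linearised Euler equations are
$$i\gamma u-2\Omega v=-p',\quad i\gamma v+Wu=-\frac{inp}r,\quad i\gamma w=-ikp,\quad (ru)'+inv+ikrw=0, \tag{2.1}$$
with $u(r_1)=u(r_2)=0$. A *growing mode* is a solution with non-zero velocity and $\operatorname{Im}\omega>0$. The flow is *stable* if it has no growing mode for any $n,k$.

Putting $u=i\psi/r$ and eliminating $v,w$ gives
$$r\gamma\psi'=nW\psi+(n^2+k^2r^2)p,\qquad r\gamma p'=(\gamma^2-\Phi)\psi-2n\Omega p. \tag{2.2}$$
By symmetry we may take $n\ge0$, and we may replace $\Omega$ by $-\Omega$. For $n=k=0$ there is no growing mode. For $n=0$, $k\ne0$ the system becomes
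$$\omega^2\{-(\psi'/r)'+k^2\psi/r\}=k^2\Phi\psi/r,$$
and the variational principle shows that there is a growing mode exactly when $\Phi<0$ somewhere.

From now on $n\ge1$. A dot denotes $d/d\tau$, where $\tau=\log r$, so that $\dot\Omega=W-2\Omega$. Set
$$c=\frac\omega n,\quad s=\Omega-c=\sigma-i\epsilon,\quad \kappa=\frac kn,\quad g=1+\kappa^2r^2,\quad P=np,$$
with $\sigma$ and $\epsilon=\operatorname{Im}c$ real. Then
$$s\dot\psi=W\psi+gP,\qquad s\dot P=(n^2s^2-\Phi)\psi-2\Omega P. \tag{2.3}$$
The quotient $m=P/\psi$ satisfies
$$\dot m=n^2s-\frac{Q(r,m)}s,\qquad Q(r,z)=(z+2\Omega)(z+W)+\kappa^2r^2z^2 . \tag{2.4}$$
The *$m$-function* $m(r,c)$ is this quotient for the solution with $\psi(r_1)=0$, $P(r_1)=1$. Growing modes correspond to poles of $m(r_2,\cdot)$ in the upper half-plane.

The quadratic $Q$ has leading coefficient $g$ and discriminant
$$\dot\Omega^2-4\kappa^2r^2\Phi. \tag{2.5}$$
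Define
$$\beta(r)=\sup\{z\in\mathbf R: Q(r,z)<0\},$$
with $\beta(r)=-\infty$ if the set is empty. The set where $\beta$ is finite is relatively open, and there $\beta$ is $C^1$ and is the larger root of $Q$.

Suppose that $\epsilon>0$, $\Omega'\le0$ and $\Phi\ge0$. Let $(\psi,P)$ be a non-trivial solution of (2.3), and put $a=-\operatorname{Im}(P\bar\psi)$. Differentiation gives
$$\Big(\frac a{|s|}\Big)^{\displaystyle\cdot}=\frac\epsilon{|s|}\Big(n^2|\psi|^2+\frac{H}{|s|^2}\Big),\qquad H=g|P|^2+(2\Omega+W)\operatorname{Re}(P\bar\psi)+\Phi|\psi|^2. \tag{2.6}$$
Where $\beta=-\infty$ we have $H\ge0$. Since the zeros of $\psi$ are isolated, $a/|s|$ is strictly increasing there.

Where $\beta$ is finite, put
$$D=P-\beta\psi,\qquad q=\partial_zQ(r,\beta),\qquad b=\operatorname{Im}(\bar sD\bar\psi).$$
The number $q$ is the square root of (2.5), so our assumptions give
$$0<q\le-\dot\Omega. \tag{2.7}$$
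Since $Q(r,\beta)=0$, we have $H=g|D|^2+q\operatorname{Re}(D\bar\psi)$ and
$$s\dot\psi=(W+g\beta)\psi+gD,\qquad s\dot D=(n^2s^2-s\dot\beta)\psi-(2\Omega+g\beta)D.$$
Hence $F=\bar sD\bar\psi$ satisfies
$$\dot F=n^2|s\psi|^2+g|D|^2-\bar s\dot\beta|\psi|^2+\frac{2\sigma\dot\Omega-i\epsilon(q+\dot\Omega)}{|s|^2}F .$$
Also $\epsilon\operatorname{Re}(D\bar\psi)=b+\sigma a$ and $\epsilon\operatorname{Re}F=\sigma b+|s|^2a$. Substituting these in (2.6) and in the imaginary part of the last equation, we obtain
$$\begin{aligned}
\dot a&=\frac{(q+\dot\Omega)\sigma}{|s|^2}\,a+\frac q{|s|^2}\,b+\epsilon\Big(n^2|\psi|^2+\frac{g|D|^2}{|s|^2}\Big),\\
\dot b&=-(q+\dot\Omega)\,a+\frac{(\dot\Omega-q)\sigma}{|s|^2}\,b-\epsilon\dot\beta|\psi|^2 .
\end{aligned} \tag{2.8}$$

Regard (2.8) as an inhomogeneous linear system for $(a,b)$. By (2.7) its off-diagonal coefficients are non-negative. If $\dot\beta\le0$, so are its inhomogeneous terms. The inequalities $a\ge0$, $b\ge0$ are then preserved as $r$ increases. They say that $m$ lies in the sector
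$$S(r)=\{z:\ \arg s\le\arg(z-\beta)\le0\},\qquad -\pi<\arg s<0 .$$
Thus the Möbius maps generated by (2.4) carry $S(r)$ into $S(r')$ for $r<r'$, and the images of these sectors at a fixed radius are nested. This leads to the following criterion.

**Theorem 2.1.** *Let $\Omega'\le0$ and $\Phi\ge0$, and fix $\kappa\in\mathbf R$. Suppose that for some $r_0\in[r_1,r_2]$ the function $\beta$ is non-increasing on $[r_1,r_0]$ and non-decreasing on $[r_0,r_2]$. Then there is no growing mode with $n\geq1$ and $k=n\kappa$.*

**Proof.** Suppose there is one. Then $a=0$ at both walls, and so is $b$ where it is defined.

The part of $[r_1,r_0]$ on which $\beta$ is finite is empty or is an interval containing $r_1$. On it $a,b\ge0$ by (2.8), and hence $\dot a\ge-Ca+\epsilon n^2|\psi|^2$ for a constant $C$. On the rest of $[r_1,r_0]$ the function $a/|s|$ is strictly increasing. Therefore $a>0$ on $(r_1,r_0]$.

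On $[r_0,r_2]$ use the variable $-\tau$ and the unknowns $(-a,b)$. The off-diagonal coefficients in (2.8) are unchanged, and the inhomogeneous terms are non-negative because $\dot\beta\ge0$. The same argument gives $a<0$ on $[r_0,r_2)$. These conclusions are incompatible with each other and with $a(r_1)=a(r_2)=0$. ∎

**Remark 2.2.** The case $\beta\equiv-\infty$ is the theorem of Howard and Gupta [9], and (2.6) is a form of their identity. For $\kappa=0$ and $\Omega'<0$ we have $\beta=-W$, which gives a criterion of Rayleigh–Fjørtoft type. Hirota and Morrison [8] extended the Rayleigh–Fjørtoft criterion to stratified parallel flows by a different method, based on neutral modes.

**Remark 2.3.** If $\Omega'<0$ and $\nu=(1-4\kappa^2\Phi/\Omega'^2)^{1/2}>0$, then
$$-2g\beta=(1+\nu)W+2(1-\nu)\Omega .$$
So $\beta$ is non-decreasing when $W>0$ and both $W$ and $\Phi/\Omega'^2$ decrease. Theorem 2.1 therefore contains the annular analogue of the result of [7].

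## 3 Properties of $m$ near the real axis

For Keplerian flow $\beta$ need not satisfy the hypothesis of Theorem 2.1, and we argue by continuity in $\kappa$.

**Lemma 3.1.** *Let $\Phi\ge0$. Every growing mode satisfies $2n\epsilon\le\max|\dot\Omega|$. The existence of a growing mode with a given $n$ persists under small changes of $\kappa$, and of $\Omega$ in $C^1$.*

**Proof.** By (2.5), $H\ge-\frac14\dot\Omega^2|\psi|^2$. If the stated bound failed, (2.6) would make $a/|s|$ strictly increasing, which is impossible since $a$ vanishes at both walls. In particular the holomorphic function $c\mapsto\psi(r_2,c)$ is not identically zero in the upper half-plane. It depends continuously on $\kappa,\Omega,W$, so Hurwitz's theorem applies. ∎

Eliminating $P$ from (2.3), and writing $\eta=\psi/s$, we get
$$\Big(\frac{\dot\psi}g\Big)^{\displaystyle\cdot}=(n^2+U)\psi,\qquad U=\frac{(W/g)^{\displaystyle\cdot}}s-\frac{\kappa^2r^2\Phi}{gs^2}, \tag{3.1}$$
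$$\Big(\frac{s^2\dot\eta}g\Big)^{\displaystyle\cdot}=\Big(n^2s^2+s\,(2\Omega/g)^{\displaystyle\cdot}-\frac{\kappa^2r^2\Phi}g\Big)\eta .$$
The fluxes $J_1=\operatorname{Im}(\bar\psi\dot\psi)/g$ and $J_2=\operatorname{Im}(\bar\eta s^2\dot\eta)/g$ therefore satisfy
$$\dot J_1=\epsilon\Big(\frac{(W/g)^{\displaystyle\cdot}}{|s|^2}-\frac{2\sigma\kappa^2r^2\Phi}{g|s|^4}\Big)|\psi|^2, \tag{3.2}$$
$$\dot J_2=-\epsilon\Big\{2\sigma\Big(\frac{|\dot\eta|^2}g+n^2|\eta|^2\Big)+(2\Omega/g)^{\displaystyle\cdot}\,|\eta|^2\Big\}. \tag{3.3}$$

**Lemma 3.2.** *Let $\Omega'<0$, $W>0$, $W'\le0$ and $\kappa\ne0$. A growing mode has $J_1<0$ at every $r>r_1$ where $\sigma\ge0$, and $J_2<0$ at every $r<r_2$ where $\sigma\le0$. In particular $\Omega(r_2)<\operatorname{Re}c<\Omega(r_1)$.*

**Proof.** Here $2\Omega>W>0$, so $W/g$ and $\Omega/g$ have negative derivatives. Also $\sigma$ is decreasing, and both fluxes vanish at both walls. Integrate (3.2) from $r_1$ and (3.3) from $r_2$. ∎

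**Theorem 3.3.** *Let $\Omega$ be real-analytic on $[r_1,r_2]$, with $\Omega'<0$, $W>0$ and $W'\le0$. Suppose that there is a growing mode with azimuthal wavenumber $n\ge1$. Then there are $\kappa>0$ and $r_c\in(r_1,r_2)$ with the following property. For $c=\Omega(r_c)$, equation (2.4) has a real meromorphic solution on $[r_c,r_2]$ which has a pole at $r_2$, is analytic at $r_c$, and satisfies $Q(r_c,m(r_c))=0$.*

**Proof.** The set of $\kappa$ admitting a growing mode is symmetric and, by Lemma 3.1, open. It is bounded, since $\beta\equiv-\infty$ for large $|\kappa|$. Its supremum $\kappa_*>0$ does not belong to it. By Lemmas 3.1 and 3.2 there are growing modes with
$$\kappa_j\to\kappa_*,\qquad c_j\to c_*=\Omega(r_c),\qquad r_c\in[r_1,r_2];$$
the limit $c_*$ is real because otherwise $\kappa_*$ would belong to the set. Put
$$R=\kappa_*^2\,\Phi(r_c)/\Omega'(r_c)^2>0,\qquad d^2=\tfrac14-R .$$
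Then $d$ is either imaginary or may be taken in $[0,\frac12)$. At $d=0$ the formulae below are understood as limits.

*The point $r_c$ is not a wall.* Suppose it is. Let $h_j=|\Omega(r_c)-c_j|\to0$, and use $\xi=s/h_j$ as a holomorphic coordinate near $r_c$. The real $r$-axis corresponds to a horizontal line in the lower half-plane, and the wall to a point $\xi_j$ with $|\xi_j|=1$. We may assume that $\xi_j\to\xi_0$. By Lemma 3.2, $\arg\xi_0\in[-\frac\pi2,0]$ if $r_c=r_1$, and $\arg\xi_0\in[-\pi,-\frac\pi2]$ if $r_c=r_2$.

In the variable $\xi$, equation (3.1) converges to $\psi_{\xi\xi}+R\xi^{-2}\psi=0$, locally uniformly for $\xi\ne0$. After normalisation, the modes therefore converge on compact subsets of $-\pi-1<\arg\xi<1$ to
$$\psi=\xi^{1/2}\,\frac{\sinh dL}d,\qquad L=\log\frac\xi{\xi_0}.$$
For this function $\xi\psi_\xi/\psi=\frac12+T$, where
$$T=d\coth dL,\qquad \operatorname{Im}T=-\frac{d\sin(2d\operatorname{Im}L)}{\cosh(2d\operatorname{Re}L)-\cos(2d\operatorname{Im}L)} .$$
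Take $\xi=X+i\operatorname{Im}\xi_0$ if $r_c=r_2$, and $\xi=-X+i\operatorname{Im}\xi_0$ if $r_c=r_1$. For large $X$ we have $\operatorname{Re}L=\log X+o(1)$ and $\frac\pi3\le|\operatorname{Im}L|\le\pi$. Hence $T$ is bounded, and $\operatorname{Im}T$ has the sign opposite to that of $\operatorname{Im}L$. Since $2\operatorname{Re}d<1$, we also have $X|\operatorname{Im}T|\to\infty$ as $X\to\infty$.

If $r_c=r_2$, then $\operatorname{Im}L>0$, and for a fixed large $X$
$$\operatorname{Im}(\psi_\xi/\psi)=X^{-1}\operatorname{Im}T+O(X^{-2})<0 .$$
As $\dot\Omega<0$, the $j$-th mode has $J_1>0$ at a point where $\sigma>0$, once $j$ is large.

If $r_c=r_1$, then $\operatorname{Im}L<0$ and
$$\operatorname{Im}(\xi^2\eta_\xi/\eta)=\operatorname{Im}\{\xi(T-\tfrac12)\}=-X\operatorname{Im}T+O(1)<0 .$$
So the $j$-th mode has $J_2>0$ at a point where $\sigma<0$. Both cases contradict Lemma 3.2.

*The limiting solution.* Now $r_c$ is an interior point. For $\operatorname{Im}c>0$ we may integrate (2.3) along a path which passes above $r_c$ on a small semicircle, since $\operatorname{Im}\Omega\le0$ in the half-disc. On this path we can let $j\to\infty$. We obtain a non-trivial solution $Y=(\psi,P)^T$ for $(\kappa_*,c_*)$ with $\psi(r_1)=\psi(r_2)=0$. The argument of $s$ changes from $0$ to $-\pi$ along the semicircle.

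The point $s=0$ is a singularity of the first kind of (2.3), with residue matrix
$$M=\frac1{\dot\Omega}\begin{pmatrix}W&g\\-\Phi&-2\Omega\end{pmatrix}\bigg|_{r=r_c}.$$
Its eigenvalues $\frac12\pm d$ do not differ by a non-zero integer. By [4, Chapter 4, Theorem 4.1], $Y=G(r)s^M\mathbf v$ near $r_c$, where $\mathbf v\neq0$ is constant, $G$ is real and analytic, and $G(r_c)=I$.

On each side of $r_c$ the system is real, and the wall condition makes $Y$ a constant multiple of a real solution. So we may take $\mathbf v$ real, and then
$$e^{-i\pi M}\mathbf v=-i\Big(\cos\pi d\;\mathbf v-i\,\frac{\sin\pi d}d\,(M-\tfrac12)\mathbf v\Big)$$
must be a multiple of a real vector. Both $\cos\pi d$ and $d^{-1}\sin\pi d$ are positive. Hence $\mathbf v$ is a real eigenvector of $M$. Since $g\ne0$, it is a multiple of $(1,z)^T$, and the eigenvector equation is $Q(r_c,z)=0$. Thus $Y$ is a scalar power of $s$ times $G(r)\mathbf v$, and $m=P/\psi$ has the stated properties. ∎

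**Remark 3.4.** The reduction to neutral modes with a single Frobenius exponent goes back to Miles [10] for stratified flows. Gallay and Smets [7] use it for vortices, together with a continuity argument and identities like (3.2) and (3.3). The walls require the additional first step above.

## 4 The linearised Euler operator

Fix $n\in\mathbf Z$ and $k\in\mathbf R$. Let $\mathcal X$ be the closed subspace of $L^2(r_1,r_2;r\,dr)^3$ defined by the last equation of (2.1) and the wall conditions. Let $\Pi$ be the orthogonal projection onto $\mathcal X$; for $(n,k)\neq(0,0)$ its kernel consists of the gradients $(p',inp/r,ikp)$ with $p\in H^1$. The linearised evolution is generated by the bounded operator
$$\mathcal L(u,v,w)=-\Pi\,(in\Omega u-2\Omega v,\ in\Omega v+Wu,\ in\Omega w).$$

**Theorem 4.1.** *If there is no growing mode with wavenumbers $n,k$, then the spectrum of $\mathcal L$ lies on the imaginary axis. Consequently $\|e^{t\mathcal L}\|\le C_\mu e^{\mu|t|}$ for every $\mu>0$.*

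**Proof.** If $n=k=0$, then $\mathcal L=0$. Otherwise let $\omega$ be non-real. The equation $(-i\omega-\mathcal L)(u,v,w)=f$ is (2.1) with $f$ added to the three momentum equations. Eliminating $v,w$ gives (2.2) with a forcing term in $L^2$.

The homogeneous boundary value problem has only the zero solution. This holds by hypothesis if $\operatorname{Im}\omega>0$, and by complex conjugation if $\operatorname{Im}\omega<0$. Variation of constants now gives a unique solution $(\psi,p)\in H^1\times H^1$, so $-i\omega$ is in the resolvent set. The bound follows from the holomorphic functional calculus. ∎

We make no claim that $C_\mu$ is uniform in $n$ and $k$.

## 5 Examples

### 5.1 Couette flow

**Theorem 5.1.** *Let $0<r_1<r_2<\infty$ and $A,B\in\mathbf R$. The flow $\Omega=A+B/r^2$ is stable if and only if $\Phi\ge0$ on $[r_1,r_2]$.*

When $\Omega(r_1)>0$, this is the familiar condition $r_2^2\,\Omega(r_2)\ge r_1^2\,\Omega(r_1)$.

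**Proof.** Necessity, and sufficiency for $n=0$, were noted in Section 2. Let $\Phi\ge0$ and $n\geq1$. Changing the sign of $\Omega$ if necessary, take $B\ge0$. Then $\Omega'\le0$, $W=2A\le2\Omega$ and
$$Q(r,z)=(z+2\Omega(r))(z+2A)+\kappa^2r^2z^2 .$$
If $Q(r,z)<0$, then $z+2A<0$. For such $z$ both terms of $Q$ are non-decreasing functions of $r$, so $Q(r',z)<0$ for all $r'<r$. Hence $\beta$ is non-increasing for every $\kappa$, and Theorem 2.1 applies with $r_0=r_2$. ∎

### 5.2 Keplerian flow

**Theorem 5.2.** *Let $\Omega\in C^2[r_1,r_2]$ satisfy $W\ge0$, $W'\le0$ and $V'\le0$. Then the flow is stable. In particular $\Omega=r^{-\alpha}$ is stable in every annulus when $1\le\alpha\le2$.*

**Proof.** Since $V'=W-\Omega$, we have $0\le W\le\Omega$. So $\Phi\ge0$, and only $n\ge1$ needs attention. Suppose that there is a growing mode.

Adding a small positive multiple of $r^{-3/2}$ to $\Omega$ makes the three hypotheses strict. They remain strict under a close $C^2$ approximation by a polynomial. By Lemma 3.1 we may therefore assume that Theorem 3.3 applies. Let $\kappa,r_c,m$ be as in that theorem, and rescale length and time so that $r_c=1$ and $c=\Omega(1)=1$.

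Put $e=W(1)\in(0,1]$ and $y=1-\Omega=-s$. Let $-\zeta$ be the larger root of $Q(1,\cdot)$. Then
$$K:=\kappa^2\zeta^2=(2-\zeta)(\zeta-e),\qquad e<\zeta<2 .$$
We shall compare $m$ with $-\zeta\Omega$.

*A differential inequality.* We claim that, for $r>1$,
$$E:=Q(r,-\zeta\Omega)-y^2-\zeta y(2\Omega-W)\le0. \tag{5.1}$$
We have $Q(r,-\zeta\Omega)=(2-\zeta)\Omega(W-\zeta\Omega)+KV^2$. So $E$ is an increasing function of $W$ and of $V^2$ when $\Omega$ is held fixed.

Suppose first that $\Omega\ge e$. Replacing $W$ by its upper bound $e$ gives
$$E\le K(V^2-1)+2y(\zeta-e)(1-\zeta)-y^2(1-\zeta^2).$$
Integrating $(r^2\Omega)'=rW\le er$ from $1$ gives $r^2(2\Omega-e)\le2-e$, and hence
$$1-V^2\ge y\Big(1-\frac{e\Omega}{2\Omega-e}\Big).$$
Therefore
$$\frac Ey\le-K\Big(1-\frac{e\Omega}{2\Omega-e}\Big)+2(\zeta-e)(1-\zeta)-(1-\Omega)(1-\zeta^2).$$
The right-hand side is a convex function of $\Omega\in[e,1]$. Its values at $\Omega=1$ and $\Omega=e$ are, respectively,
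$$-\frac{2(\zeta-e)^2}{2-e}\qquad\text{and}\qquad-K(1-e)-(1+e)(1-\zeta)^2 .$$
Both are non-positive, so (5.1) holds in this case.

Suppose next that $\Omega\le e$. Use $W\le\Omega$, $V\le1$ and $K\le(2-\zeta)(\zeta-1+y)$. Since $\Omega+y=1$, we obtain
$$E\le(2-\zeta)\{(\zeta-1)(1-\Omega^2)+y\}-y^2-\zeta y\Omega=-(1-\zeta)^2(y^2+2y\Omega).$$
This proves (5.1).

*The comparison.* Let $r_3\le r_2$ be the first pole of $m$ to the right of $1$, and put $Z=m+\zeta\Omega$. By (2.4) and (5.1), on $(1,r_3)$,
$$y\dot Z=E-(n^2-1)y^2+NZ\le NZ,\qquad N=\partial_zQ(r,-\zeta\Omega)+gZ .$$
Thus $Z\exp(-\int N y^{-1}d\tau)$ is non-increasing. Near the pole $\dot m\sim gm^2/y$, so $Z\to+\infty$ as $r\uparrow r_3$. It follows that $Z>0$ on $(1,r_3)$.

On the other hand $Z(1)\le0$, because $m(1)$ is a root of $Q(1,\cdot)$. Hence $Z(1)=0$, and $Z=O(y)$ by analyticity. By (2.5), $N(1)=\nu\dot y(1)$, where $0\le\nu<1$ because $\kappa^2\Phi>0$. So $N/y=\nu\dot y/y+O(1)$ near $r=1$. The monotonicity above then gives $Z\ge Cy^\nu$ as $r\downarrow1$, with $C>0$. This contradicts $Z=O(y)$. ∎

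### 5.3 An unstable vortex with decreasing vorticity

The fluid now fills $\mathbf R^3$, and a mode is required to have velocity in $L^2(0,\infty;r\,dr)$. Let
$$\Omega_0(r)=\frac1{1+r^2},\qquad W_0(r)=\frac2{(1+r^2)^2}$$
be the Kaufmann–Scully vortex, which is stable by [7].

**Theorem 5.3.** *For all sufficiently small $\delta>0$, the vortex $\Omega(r)=\Omega_0(r)+\Omega_0(\delta r)$ has a growing mode with $n=2$ and $k=2\delta$. Its vorticity $W_0(r)+W_0(\delta r)$ is positive and strictly decreasing, and its circulation is finite.*

**Proof.** Put $\rho=\delta r$, so that $\kappa=\delta$ and $g=1+\rho^2$. Equation (3.1) has two limits as $\delta\to0$. At fixed $\rho$ it tends to the *wide equation*, which is (3.1) for $\Omega_0(\rho)$ with $\kappa=1$. At fixed $r$ it tends to the *narrow equation*
$$\ddot\psi=(4+\dot W_0/s)\psi,\qquad s=1+\Omega_0(r)-c .$$

*Step 1: a neutral mode of the wide equation.* Consider the Hilbert space with squared norm $\int(|\dot\psi|^2/g+4|\psi|^2)\,d\tau$. For real $c>1$ the function $U$ of the wide equation is continuous and tends to zero at both ends. So $\int U|\psi|^2d\tau$ defines a compact self-adjoint operator, which is norm-continuous in $c$.

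For $c=2$ we have $U\ge-4\rho^2/g^4\ge-1$, so the operator is bounded below by $-\frac14$. For $c=1$ we have $U=12g^{-3}-4\rho^{-2}g^{-2}$, which tends to $-\infty$ as $\rho\to0$. A test function supported at small $\rho$ then shows that the lowest eigenvalue is less than $-1$ when $c$ is close to $1$. It therefore equals $-1$ for some $c_0\in(1,2)$. At $c=c_0$ the wide equation has a non-trivial solution in the Hilbert space.

Define $r_c$ by $1+\Omega_0(r_c)=c_0$, and fix $r_0>r_c$. Let $\mathcal D$ be a small disc centred at $c_0$. For $c\in\mathcal D$ and $r\ge r_0$, the quantity $\sigma$ is negative and bounded away from zero, uniformly in $\delta$.

*Step 2: the solution regular on the axis.* Let $\psi^-$ be the solution of (3.1) with $\psi^-\sim r^2$ at $0$, continued to $r_0$ along a path passing just above $r_c$. For small $\delta$ its Cauchy data at $r_0$ are holomorphic in $c\in\mathcal D$. As $\delta\to0$ they converge uniformly to those of the corresponding solution $\psi_0^-$ of the narrow equation. When $\operatorname{Im}c>0$ the path can be moved back to the real axis, since $\operatorname{Im}\Omega\le0$ in the first quadrant.

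Take $c=c_0$. The function $\varphi=rs$ solves the narrow equation with $4$ replaced by $1$. Hence
$$(\varphi\dot\psi_0^--\dot\varphi\psi_0^-)^{\displaystyle\cdot}=3\varphi\psi_0^- .$$
It follows that on $(0,r_c)$ both $\psi_0^-/\varphi$ and this Wronskian are positive and increasing. The Frobenius exponents at $r_c$ are $0$ and $1$. If $\psi_0^-(r_c)$ were zero, then $\psi_0^-$ would be analytic at $r_c$ and the Wronskian would vanish there. So $\psi_0^-(r_c)\ne0$.

The leading logarithmic term of $\psi_0^-$ is $\psi_0^-(r_c)\,\dot W_0\,\dot\Omega_0^{-2}\,s\log s$, with coefficients evaluated at $r_c$. Beyond $r_c$ we have $\log s=\log|s|-i\pi$, and the two fluxes are equal and constant. Therefore
$$J_1(r_0)=J_2(r_0)=-\pi\,\psi_0^-(r_c)^2\,\frac{\dot W_0(r_c)}{\dot\Omega_0(r_c)}<0. \tag{5.2}$$

*Step 3: the solution decaying at infinity.* With $U=0$, equation (3.1) has the solutions $\rho K_2'(2\rho)$ and $\rho I_2'(2\rho)$, where $K_2,I_2$ are modified Bessel functions. For $\rho\ge1$ we have $U=O(\rho^{-4})$, uniformly in $\delta$ and $c\in\mathcal D$. The usual Volterra equation gives a solution $\psi^+\sim\rho K_2'(2\rho)$ at infinity, holomorphic in $c$. At fixed $\rho$ it converges as $\delta\to0$ to the corresponding solution $\psi_w$ of the wide equation.

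For $r_0\le r\le1/\delta$, the vector $Y=\rho^2(\psi^+,\dot\psi^+/g)^T$ satisfies
$$\dot Y=(\mathcal A+\mathcal E)Y,\qquad \mathcal A=\begin{pmatrix}2&1\\4&2\end{pmatrix},\qquad \|\mathcal E\|\le C(r^{-4}+\rho^2).$$
The matrix $\mathcal A$ has eigenvalues $0$ and $4$. So $e^{-t\mathcal A}$ is bounded for $t\ge0$ and tends to the spectral projection onto $(1,-2)^T$ as $t\to\infty$. The same estimates, applied to the two limiting equations, show that
$$\Delta(c)=\lim_{\rho\to0}\rho^2\psi_w(\rho)$$
exists and is holomorphic, and that the narrow equation has a unique solution $\psi_0^+\sim r^{-2}$ at infinity.

By Gronwall's inequality, the backward propagator for $Y$ from $r=\rho_1/\delta$ to $r=R_1$ differs from the projection by $O(R_1^{-4}+\rho_1^2)+o(1)$ as $\delta\to0$. Let $\delta\to0$, and then let $\rho_1\to0$ and $R_1\to\infty$. We obtain, uniformly on $\mathcal D$,
$$\delta^2(\psi^+,\dot\psi^+/g)(r_0)\longrightarrow\Delta(c)\,(\psi_0^+,\dot\psi_0^+)(r_0). \tag{5.3}$$

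The equality $\Delta(c)=0$ means that $\psi_w=O(\rho^2)$ at $0$. Hence $\Delta(c_0)=0$ by Step 1. For non-real $c\in\mathcal D$ we have $\Delta(c)\neq0$. Otherwise $J_2$ would vanish at both ends, while being strictly monotone by (3.3).

*Step 4: conclusion.* At $c=c_0$ the solution $\psi_0^+$ is real. By (5.2) it is independent of $\psi_0^-$. By (5.3), $\delta^2$ times the Wronskian of $\psi^-$ and $\psi^+$ at $r_0$ therefore converges to a holomorphic function with an isolated zero at $c_0$. Hurwitz's theorem gives points $c_\delta\to c_0$ at which $\psi^-$ and $\psi^+$ are proportional.

By (5.2) and continuity, this common solution has $J_2(r_0)<0$ for small $\delta$. Integrating (3.3) from $r_0$ to infinity gives
$$J_2(r_0)=\operatorname{Im}c_\delta\int_{\log r_0}^\infty\Big\{2\sigma\Big(\frac{|\dot\eta|^2}g+4|\eta|^2\Big)+(2\Omega/g)^{\displaystyle\cdot}\,|\eta|^2\Big\}\,d\tau .$$
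The integral is negative, so $\operatorname{Im}c_\delta>0$. The solution is then defined on the whole real half-line. It is $O(r^2)$ at the axis and decays exponentially at infinity, so it is a growing mode. ∎

**Remark 5.4.** The vortex of Theorem 5.3 satisfies the hypothesis of [7] on $W$, so their hypothesis on $\Phi/\Omega'^2$ cannot be dropped.

For non-real $c$, the solutions vanishing at $r_1$ and at $r_2$ converge, after normalisation, to $\psi^-$ and $\psi^+$ as $r_1\to0$ and $r_2\to\infty$. By Hurwitz's theorem the same flow is unstable in every sufficiently wide annulus. Hence the hypothesis $V'\le0$ cannot be dropped from Theorem 5.2. The power laws with $0<\alpha<1$ are not decided by our results.

**Remark 5.5.** The mode in Theorem 5.3 is a wave of the wide vortex, amplified at a critical layer inside the narrow one. Amplification of this kind is known for sound waves in compressible discs; see Tsang and Lai [15].
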